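\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{qtn}{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\bfM}{\mathbf{M}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\del}{\delta}
\newcommand{\Del}{\Delta}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
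\newcommand{\conj}{\overline}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\Hp}{H^1_{\mathrm{par}}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{Thin monodromy of higher rank with two moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct two-parameter families of Galois covers of the projective line whose Prym varieties have two moduli and thin monodromy, although the Zariski closure of the monodromy is almost $\bbQ$-simple and has no real factor of rank one. The real points of the Zariski closure form a power of $\SO^*(12)$. Modulo $\pm 1$, the monodromy group is isomorphic to a cocompact Deligne--Mostow lattice in $\PU(2,1)$. Thus the arithmeticity question of Griffiths and Schmid has a negative answer even in the presence of both higher rank and more than one modulus. We also obtain abelian schemes over compact ball quotients with finite period map and faithful thin monodromy of this type.
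\end{abstract}

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:Intro}
%%%%%%%%%%%%%%%%%%%%

Moving the branch points of a Galois cover of $\bbP^1$ produces a family of curves with an action of a finite group. Each irreducible rational representation of the group cuts out a family of Prym varieties, and hence a monodromy group. A monodromy group is \emph{arithmetic} if it has finite index in the integer points of its Zariski closure, and \emph{thin} otherwise. Griffiths and Schmid \cite{GS} asked whether the monodromy of a smooth projective family is always arithmetic. See \cite{Sarnak} for a survey.

For the Wiman--Edge pencil of icosahedral curves, Farb and Looijenga \cite{FL} showed that the answer is yes, and Stover \cite{Stover} found the congruence conditions that define the monodromy. The answer is also yes for many families with more parameters \cite{ACampo, GLLM, Venky}. To our knowledge, the counterexamples in the literature with almost $\bbQ$-simple Zariski closure are of two kinds. In the first, the Zariski closure has a real factor of rank one. This covers nonarithmetic triangle groups \cite{CW}, nonarithmetic lattices in $\PU(2,1)$ and $\PU(3,1)$ \cite{DM, BU}, and hyperbolic hypergeometric groups \cite{FMS}. Nori's example \cite{Nori}, whose Zariski closure is a product, also has rank one factors. The second kind begins with the thin subgroups of $\Sp_4(\bbZ)$ found by Brav and Thomas \cite{BT}; see \cite{BDN, Filip, YZ} for later work. These have higher rank, but they all come from families over a curve.

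This leaves open the possibility that higher rank forces arithmeticity as soon as a family has at least two moduli. We show that it does not, even for Galois covers of $\bbP^1$.

We first describe the families. For $N \ge 3$, let
\[
A_N = (\bbZ[i] / N\bbZ[i]) \rtimes \bbZ / 8,
\]
where $1 \in \bbZ / 8$ acts as multiplication by $i$. Let $u : B_N \to \bbP^1$ be the $A_N$-cover branched over $0, 1, \infty$ for which the standard loops around $0$ and $1$ map to $(0,1)$ and $(1,1)$. For distinct $x, y \in \bbC \ssm \{0,1\}$, let $C_{x,y}$ be the smooth model of the curve
\begin{equation}\label{eq:Curve}
\left(\frac{t^2 + t^{-2}}{2}\right)^2 = \frac{u - x}{y - x}
\end{equation}
in $B_N \times \bbP^1$. It has genus $48 N^2 + 1$ and is a Galois cover of the $u$-line branched over five points. The group is $A_N \times D$, where $D$ is dihedral of order eight.

In \S\ref{sec:Facts} we define an irreducible representation of $A_N \times D$ of dimension $8$ whose character field is $K_N = \bbQ(\cos(2 \pi / N))$. Let $H_N \subset H^1(C_{x,y}, \bbQ)$ be the corresponding rational isotypic component, and let $\Lam_N < \GL(H_N)$ be its monodromy group as $x$ and $y$ vary. Finally, let $\Gam < \PU(2,1)$ be the cocompact Deligne--Mostow lattice with weights $\frac{1}{8}(5,5,2,2,2)$, acting on the unit ball $\bbB \subset \bbC^2$.

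\begin{thma}
There is an $N_0$ such that the following hold for all $N \ge N_0$.
\begin{enumerate}
\item The Zariski closure $\bfM$ of $\Lam_N$ is the restriction of scalars from $K_N$ to $\bbQ$ of a form of $\SO_{12}$, and $\bfM(\bbR) \cong \SO^*(12)^{[K_N : \bbQ]}$. In particular, $\bfM$ is almost $\bbQ$-simple and each real factor has rank three.
\item The group $\Lam_N$ contains $-1$, and $\Lam_N / \{\pm 1\} \cong \Gam$.
\item The group $\Lam_N$ has infinite index in $\bfM(\bbZ)$.
\end{enumerate}
\end{thma}

Theorem~A is proved in \S\ref{sec:Closure}. In \S\ref{sec:Period} we show that the Prym varieties attached to $H_N$ do have two moduli, and that they fill out a complete surface.

\begin{thmb}
For $N \ge N_0$, the period map of $H_N$ has two-dimensional image. After a finite base change and a quadratic twist, the associated family of abelian varieties extends to a polarized abelian scheme over a smooth compact quotient $S$ of $\bbB$, with the following properties.
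\begin{enumerate}
\item The monodromy representation maps $\pi_1(S)$ isomorphically onto a finite index subgroup of $\Lam_N$.
\item The period map of $S$ is finite, and it lifts to a quasi-isometric embedding of $\bbB$ in Siegel space.
\end{enumerate}
\end{thmb}

The proof is by deformation. The groups $A_N$ are quotients of a central extension of the Euclidean $(4,4,2)$ triangle group, which has a continuous family of unitary representations $U_s$. These give local systems $W_s$ of rank $12$ on the base, and $H_N$ is built from the Galois conjugates of $W_{1/N}$. The local monodromy of $W_s$ does not depend on $s$, and it satisfies the defining relations of $\Gam$ up to sign (\S\ref{sec:Local}). At $s = 0$, the local system splits into the uniformizing representation of $\Gam$, its complex conjugate, and two unitary representations (\S\ref{sec:Ball}). This sum is Anosov, so $W_s$ stays faithful on $\Gam$ for small $s$. On the other hand, $W_s$ is Zariski dense in $\SO_{12}$ for small $s \neq 0$.

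Two ingredients of this strategy have precedents. Filip \cite{Filip} used Anosov representations to prove thinness for variations of Hodge structure over curves. Ballas and Long \cite{BL} produced thin groups by deforming real hyperbolic lattices and specializing the parameter. What is needed here is a deformation in which representations of geometric origin accumulate at the Anosov point.

We end the introduction with two limitations of the argument. It gives no explicit value for $N_0$, and it depends on a numerical coincidence for which we have no analogue in higher dimensions.

\begin{qtn}
Is $\Lam_N$ thin for $N = 3$, $4$, or $6$, where $K_N = \bbQ$?
\end{qtn}

\begin{qtn}
Are there families with arbitrarily many moduli and thin monodromy whose Zariski closure is almost $\bbQ$-simple with no real factor of rank one?
\end{qtn}

%%%%%%%%%%%%%%%%%%%%
\section{Background and notation}\label{sec:Facts}
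%%%%%%%%%%%%%%%%%%%%

Set $\zeta = e^{2 \pi i / 8}$ and $P = \bbP^1 \ssm \{0,1,\infty\}$. The group $\pi_1(P)$ has positively oriented peripheral generators $g_0, g_1, g_\infty$ with $g_0 g_1 g_\infty = 1$. We identify local systems with their monodromy representations.

\subsection{Two quotients of $\pi_1(P)$}

Send $g_0, g_1, g_\infty$ to
\[
b_x = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad b_y = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \qquad b_\infty = (b_x b_y)^{-1}.
\]
This defines a rational orthogonal local system $F$ on $P$ with monodromy group $D$. The eigenvalues of $b_\infty$ are $i$ and $-i$. The left side of \eqref{eq:Curve} is the associated $D$-cover.

Next, let $\Del = \bbZ[i] \rtimes \bbZ / 8$, with product $(v,k)(w,l) = (v + i^k w, k + l)$. Send $g_0, g_1, g_\infty$ to the generators
\[
a_0 = (0,1), \qquad a_1 = (1,1), \qquad a_\infty = (a_0 a_1)^{-1}.
\]
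The element $z = (0,4)$ is central, and
\[
a_0^4 = a_1^4 = a_\infty^2 = z.
\]
Call a finite-dimensional complex representation of $\Del$ \emph{odd} if $z$ acts by $-1$. In an odd representation, the eigenvalues of $a_0$ and $a_1$ are primitive eighth roots of unity, and those of $a_\infty$ lie in $\{\pm i\}$. For each $\lam$ with $\lam^4 = -1$ there is an odd character $\chi_\lam(v,k) = \lam^k$. For $s \in \bbR$, let $U_s$ be the odd representation induced from the character
\[
(m + n i, 4 e) \mapsto (-1)^e \exp(2 \pi i s m)
\]
of the normal subgroup $\bbZ[i] \times \langle z \rangle$. These form a continuous family of representations on $\bbC^4$.

\begin{lem}\label{lem:U}
The representations $U_s$ have the following properties.
\begin{enumerate}
\item Each primitive eighth root of unity is a simple eigenvalue of $a_0$ and of $a_1$. Each of $\pm i$ is a double eigenvalue of $a_\infty$.
\item $U_0$ is the sum of the four characters $\chi_\lam$.
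\item $U_s$ is irreducible when $2 s \notin \bbZ$. Moreover, $U_s \cong U_{s'}$ if and only if $s' \equiv \pm s$ modulo $\bbZ$.
\item $U_s$ is unitary and preserves a symplectic form.
\end{enumerate}
\end{lem}

\begin{pf}
The character of $U_s$ vanishes outside $\bbZ[i] \times \langle z \rangle$, which gives (1). Frobenius reciprocity gives (2). The element $m + ni$ acts with eigenvalues $\exp(\pm 2 \pi i s m)$ and $\exp(\pm 2 \pi i s n)$. These four characters of $\bbZ[i]$ form one $\Del$-orbit, determine $\pm s$, and are distinct when $2 s \notin \bbZ$. This proves (3). For (4), induce first to the subgroup generated by $\bbZ[i]$ and $a_0^2$. There $\bbZ[i]$ acts by diagonal matrices in $\SU(2)$, and $a_0^2$ acts by $\left(\begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix}\right)$. Inducing a representation in $\SU(2)$ gives one that is unitary and symplectic.
\end{pf}

The representation $U_{1/N}$ factors through $A_N$, and its Galois conjugates are the $U_{k/N}$ with $k \in (\bbZ / N)^* / \{\pm 1\}$. Thus $U_{1/N} \otimes F$ is an irreducible representation of $A_N \times D$ with character field $K_N$. This is the representation that defines $H_N$.

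\subsection{The local systems $W(U)$}

Let $\calL$ be a local system on a punctured sphere $\jmath : \Sig \hookrightarrow \bbP^1$. Its parabolic cohomology $\Hp(\Sig, \calL) = H^1(\bbP^1, \jmath_* \calL)$ is the space of classes in $H^1(\Sig, \calL)$ that vanish near every puncture. If one of the local monodromies $\gam_j$ does not have eigenvalue $1$, then the Euler characteristic formula gives
\begin{equation}\label{eq:Dim}
\dim \Hp(\Sig, \calL) = \sum_j \rk(\gam_j - 1) - 2 \rk \calL.
\end{equation}

Define
\begin{align*}
Y &= \{(x,y) \in \bbC^2 : x, y \notin \{0,1\},\ x \neq y\}, \\
Z &= \{(u,x,y) \in \bbC \times Y : u \notin \{0,1,x,y\}\},
\end{align*}
and set $\Pi = \pi_1(Y)$. Then $Y$ is the moduli space $M_{0,5}$ of five points labeled $0, 1, \infty, x, y$. Its compactification $\conj{M}_{0,5}$ has a boundary divisor $E_{jk}$ for each pair of labels. Let $T_{jk} \in \Pi$ be a positive meridian of $E_{jk}$, which is well defined up to conjugacy. There are two maps $p, q : Z \to P$, namely
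\[
p = u, \qquad q = \frac{u - x}{y - x}.
\]

For an odd representation $U$ of dimension $r$, let $W(U)$ be the local system on $Y$ formed by the parabolic cohomology of $p^* U \otimes q^* F$ on the fibers of $Z \to Y$. The local monodromies at $0, 1, \infty, x, y$ are
\[
a_0 \otimes 1, \quad a_1 \otimes 1, \quad a_\infty \otimes b_\infty, \quad 1 \otimes b_x, \quad 1 \otimes b_y.
\]
They contribute $2r, 2r, r, r, r$ to \eqref{eq:Dim}, so $W(U)$ has rank $3r$. We write $W_s = W(U_s)$.

\begin{lem}\label{lem:Prym}
The curve $C_{x,y}$ is connected, and as local systems on $Y$,
\[
H_N \otimes \bbC \cong \bigoplus_{k \in (\bbZ / N)^* / \{\pm 1\}} W_{k/N}^{\oplus 8}.
\]
\end{lem}

\begin{pf}
The maps $p$ and $q$ define a homomorphism $\pi_1(Z) \to A_N \times D$, and the curves $C_{x,y}$ are the compactified fibers of the associated cover. The fundamental group of a fiber $\Sig$ of $Z \to Y$ maps onto each factor. Its image contains conjugates of $(1, b_x)$ and $(1, b_y)$, so it contains $1 \times D$ and is the whole product. Thus $C_{x,y}$ is connected. Decomposing the regular representation gives $H^1(C_{x,y}, \bbC) = \bigoplus \Hp(\Sig, R) \otimes R^*$, where $R$ runs over the irreducible representations of $A_N \times D$. This is compatible with monodromy, and the lemma follows.
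\end{pf}

\begin{lem}\label{lem:Family}
In suitable bases, the representations $W_s : \Pi \to \GL_{12}(\bbC)$ depend continuously on $s \in \bbR$. Each is conjugate into $\SO^*(12)$.
\end{lem}

\begin{pf}
Realize all the $p^* U_s \otimes q^* F$ on one vector space $L = \bbC^8$. Let $\gam_1, \dots, \gam_5$ be peripheral generators for $\pi_1(\Sig)$ with product $1$, where $\gam_1$ goes around $0$. Parabolic cocycles form the kernel of the map
\[
\bigoplus_j (\gam_j - 1) L \to L, \qquad (c_j) \mapsto c_1 + \gam_1 c_2 + \dots + \gam_1 \cdots \gam_4 c_5.
\]
The summands have constant dimension, and the map is onto since $\gam_1 - 1$ is invertible. Therefore the parabolic cocycles form a vector bundle over $\bbR$, in which the coboundaries form a subbundle. The group $\Pi = \pi_1(Z) / \pi_1(\Sig)$ acts continuously on the quotient bundle, which is trivial.

By Lemma~\ref{lem:U}(4), $L$ has an invariant symplectic form $\omega$ and an invariant antilinear map $J$ with $J^2 = -1$ and $\omega(Jv, Jw) = \conj{\omega(v,w)}$. Poincar\'e duality turns $\omega$ into a nondegenerate symmetric form on $W_s$, compatible with $J$ in the same way. The orthogonal transformations commuting with $J$ form the real form $\SO^*(12)$ of $\SO_{12}(\bbC)$.
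\end{pf}

\subsection{Three known results}

Let $\mu = (\mu_0, \mu_1, \mu_\infty, \mu_x, \mu_y)$ have entries in $(0,1)$ with integer sum $|\mu|$, and set $t_j = e^{2 \pi i \mu_j}$. The rank one local system on $\Sig$ with local monodromies $t_j$ has three-dimensional first cohomology. As the punctures move, this defines a projective representation $\rho_t : \Pi \to \PGL_3(\bbC)$.

We write $\rho$ for the case $\mu = \frac{1}{8}(5,5,2,2,2)$. Here no subset of the weights has sum $1$, and $\mu_j + \mu_k < 1$ for all pairs other than $\{0,1\}$. For these nine pairs,
\[
n_{jk} = (1 - \mu_j - \mu_k)^{-1} = \begin{cases} 2 & j, k \in \{\infty, x, y\}, \\ 8 & j \in \{0,1\},\ k \in \{\infty, x, y\}. \end{cases}
\]
The integrality condition of Deligne and Mostow therefore holds, and their results read as follows.

\begin{thm}[Cor.~2.21, Thm.~10.19, Thm.~11.4 \cite{DM}]\label{thm:DM}
The representation $\rho_t$ lies in the projective unitary group of a hermitian form of signature $(|\mu| - 1, 4 - |\mu|)$. The group $\Gam = \rho(\Pi)$ is a cocompact lattice in $\PU(2,1)$. The cover of $Y$ defined by $\ker \rho$ is equivariantly isomorphic to the complement in $\bbB$ of a locally finite union of complex lines. Each line lies over some $E_{jk}$ with $\{j,k\} \neq \{0,1\}$, with ramification index $n_{jk}$.
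\end{thm}

Since $\bbB$ is simply connected, the fundamental group of this complement is normally generated by meridians. This gives:

\begin{cor}\label{cor:Presentation}
The kernel of $\rho$ is normally generated in $\Pi$ by the nine elements $T_{jk}^{n_{jk}}$.
\end{cor}

For $\al \neq 1$, let $\calK_\al$ be the rank one local system on $\bbC^*$ with monodromy $\al$, and write $\calK_\al(u - y)$ for its pullback under $u - y$. The \emph{middle convolution} $\MC_\al(U)$ of a local system $U$ on $P$ is the local system on $P$ with fibers
\[
\MC_\al(U)_y = \Hp\big(P \ssm \{y\},\, U \otimes \calK_\al(u - y)\big).
\]

\begin{thm}[Ch.~2--3 \cite{Katz}; see also \cite{DR}]\label{thm:Katz}
If $U$ is irreducible of rank at least two, then $\MC_\al(U)$ is irreducible and $\MC_{1/\al}(\MC_\al(U)) \cong U$.
\end{thm}

Lastly, let $\sig_1 \ge \sig_2 \ge \cdots$ denote singular values, and let $|\gam|$ denote word length in $\Gam$. A representation $\phi : \Gam \to \PGL_{12}(\bbC)$ is \emph{$2$-dominated} if there are $c, \ep > 0$ with
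\[
\frac{\sig_2(\phi(\gam))}{\sig_3(\phi(\gam))} \ge c\, e^{\ep |\gam|} \quad \text{for all } \gam \in \Gam.
\]
By \cite{KLP, BPS}, this is equivalent to being Anosov with respect to the stabilizer of a $2$-plane. The stability of Anosov representations thus gives:

\begin{thm}[\cite{Labourie, GW, KLP, BPS}]\label{thm:Open}
The $2$-dominated representations form an open subset of $\Hom(\Gam, \PGL_{12}(\bbC))$.
\end{thm}

%%%%%%%%%%%%%%%%%%%%
\section{The local monodromy}\label{sec:Local}
%%%%%%%%%%%%%%%%%%%%

In this section we compute the action of each $T_{jk}$ on $W(U)$. Take a small disk with coordinate $\tau$, transverse to $E_{jk}$ at a general point. The stable curve over $\tau = 0$ has two components. The first carries the points $j$ and $k$, and the second carries the other three. Correspondingly, the vanishing circle $\del$ cuts a nearby fiber $\Sig$ into two pieces $\Sig'$ and $\Sig''$, each of which we regard as a punctured sphere.

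Let $\calL$ be a local system on the part of $Z$ over the punctured disk. Its monodromies around the two components of the central fiber are automorphisms $m'$ of $\calL|_{\Sig'}$ and $m''$ of $\calL|_{\Sig''}$. The following fact is standard.

\begin{lem}\label{lem:Twist}
Suppose that the monodromy of $\calL$ along $\del$ does not have eigenvalue $1$. Then
\[
\Hp(\Sig, \calL) = \Hp(\Sig', \calL) \oplus \Hp(\Sig'', \calL),
\]
and $T_{jk}$ acts on the two summands through $m'$ and $m''$.
\end{lem}

\begin{pf}
The family is topologically a product away from the node. Over a circle around $\tau = 0$, it is therefore the union of $\Sig' \times S^1$ and $\Sig'' \times S^1$ along a bundle of circles $\del$. The factor $S^1$ acts on the coefficients by $m'$ and $m''$, respectively. Since $H^*(\del, \calL) = 0$, the Mayer--Vietoris sequence proves the lemma.
\end{pf}

We denote the two summands by $W'$ and $W''$.

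\begin{prop}\label{prop:Table}
Let $U$ be odd of dimension $r$ and $\calL = p^* U \otimes q^* F$. Lemma~\ref{lem:Twist} applies to all ten boundary divisors, with the following data. The monodromy along $\del$ is given up to inversion, and the other five pairs are obtained by exchanging $x$ with $y$ or $0$ with $1$.
\[
\begin{array}{c|c|c|c|c|c}
\{j,k\} & \del & m' & m'' & \dim W' & \dim W'' \\ \hline
\{x,y\} & 1 \otimes b_\infty & 1 & 1 \otimes b_\infty & 0 & 3r \\
\{x,\infty\} & a_\infty^{-1} \otimes b_y & a_\infty \otimes 1 & 1 \otimes b_y & 0 & 3r \\
\{0,x\} & a_0 \otimes b_x & a_0 \otimes b_x & 1 & r & 2r \\
\{0,\infty\} & a_1 \otimes b_\infty^{-1} & 1 \otimes b_\infty & a_1 \otimes 1 & r & 2r \\
\{0,1\} & a_\infty \otimes 1 & 1 & a_\infty \otimes 1 & 2r & r
\end{array}
\]
\end{prop}

\begin{pf}
Use the following coordinates, in which $c_1, c_2$ are general constants and $v$ is a coordinate on the relevant component.
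\[
\begin{array}{c|c|c|c}
\{j,k\} & \text{degeneration} & \Sig' & \Sig'' \\ \hline
\{x,y\} & x = y + \tau & u = y + \tau v & u = v \\
\{x,\infty\} & x = 1/\tau & u = v / \tau & u = v \\
\{0,x\} & x = \tau & u = \tau v & u = v \\
\{0,\infty\} & (x,y) = (1 + c_1 \tau, 1 + c_2 \tau) & u = v & u = 1 + \tau v \\
\{0,1\} & (x,y) = (c_1 / \tau, c_2 / \tau) & u = v & u = v / \tau
\end{array}
\]
Fix a general $v$ and let $\tau$ circle $0$. Each of $p$ and $q$ either stays near a point of $P$ or makes one small positive loop around a puncture, and this determines $m'$ and $m''$. For example, on $\Sig''$ in the second row, $p$ is constant and $q = 1 + (y - v) \tau + O(\tau^2)$, so $m'' = 1 \otimes b_y$.

In the five rows, $\del$ encloses the finite punctures $\{x,y\}$, $\{0,1,y\}$, $\{0,x\}$, $\{1,x,y\}$, and $\{0,1\}$. This gives the stated monodromies along $\del$. Their eigenvalues are primitive eighth roots of unity in the third and fourth rows, and lie in $\{\pm i\}$ in the others. So Lemma~\ref{lem:Twist} applies, $\del$ contributes $2r$ to \eqref{eq:Dim}, and the dimensions follow.
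\end{pf}

The vanishing of $W'$ in the first two rows is what makes the construction work.

\begin{cor}\label{cor:Factor}
For every odd $U$, the following relations hold on $W(U)$:
\[
T_{xy}^2 = -1, \qquad T_{x \infty}^2 = T_{y \infty}^2 = 1, \qquad T_{jk}^8 = 1 \quad (j \in \{0,1\},\ k \in \{\infty, x, y\}).
\]
Consequently, the image of $\ker \rho$ in $\GL(W(U))$ is $\{\pm 1\}$.
\end{cor}

\begin{pf}
Read off the relations from Proposition~\ref{prop:Table} and apply Corollary~\ref{cor:Presentation}.
\end{pf}

We will also need some eigenvalues. All the $T_{jk}$ act with finite order, so they are diagonalizable.

\begin{lem}\label{lem:Eigen}
The following hold.
\begin{enumerate}
\item On $W_s$, each of $T_{0x}, T_{0y}, T_{1x}, T_{1y}$ has the four simple eigenvalues $\zeta, \zeta^3, \zeta^5, \zeta^7$, and the eigenvalue $1$ with multiplicity $8$.
\item On $W(\chi_\lam)$, the eigenvalues of $T_{0x}$ and $T_{0y}$ are $(1, 1, \lam^{-3})$, those of $T_{01}$ are $(1, 1, \lam^{-2})$, and those of $T_{0 \infty}$ are $(\lam, \lam, \lam^{-2})$.
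\end{enumerate}
\end{lem}

\begin{pf}
For the pair $\{0,x\}$, both $p$ and $q$ map $\Sig'$ into a punctured disk around $0$. Hence $\calL|_{\Sig'}$ is a sum of rank one local systems indexed by an eigenvalue $\lam$ of $a_0$ and an eigenvalue $\ep$ of $b_x$. Such a summand has monodromy $\lam$ at $0$ and $\ep$ at $x$, and $m' = \lam \ep$. By \eqref{eq:Dim}, its parabolic cohomology is zero if $\ep = 1$ and is a line if $\ep = -1$. The eigenvalues on $W'$ are therefore the numbers $-\lam = \lam^{-3}$. The same argument applies to $T_{0y}$, $T_{1x}$, and $T_{1y}$. With Lemma~\ref{lem:U}(1), this proves (1) and the first claim in (2).

The claim for $T_{01}$ holds because $\chi_\lam(a_\infty) = \lam^{-2}$. For $T_{0 \infty}$ we have $m'' = \lam$. On $\Sig'$ the local system splits according to the eigenvalues $\beta = \lam^{\pm 2}$ of $b_\infty$. The summand for $\beta$ has $m' = \beta$ and monodromy $\lam^{-2} \beta$ at $\infty$, so only $\beta = \lam^{-2}$ contributes to $W'$.
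\end{pf}

%%%%%%%%%%%%%%%%%%%%
\section{The action on the ball}\label{sec:Ball}
%%%%%%%%%%%%%%%%%%%%

By Corollary~\ref{cor:Factor} and Lemma~\ref{lem:Family}, the $W_s$ induce a continuous family of representations
\[
\phi_s : \Gam \to \PGL_{12}(\bbC).
\]
We now identify $\phi_0$ and deduce that $\phi_s$ is faithful for small $s$. Recall that $W_0$ is the sum of the four local systems $W(\chi_\lam)$.

\begin{prop}\label{prop:Identify}
The projectivization of $W(\chi_\lam)$ is conjugate to $\rho_t$ for
\[
t = (\lam^{-1}, \lam^{-1}, \lam^{-2}, \lam^{-2}, \lam^{-2}).
\]
It is Zariski dense in $\PGL_3(\bbC)$. For $\lam = \zeta^3$ it is conjugate to $\rho$.
\end{prop}

\begin{pf}
Both representations are defined over $\bbQ(\zeta)$, compatibly with Galois conjugation. So we may take $\lam = \zeta^3$. Then $t = (\zeta^5, \zeta^5, \zeta^2, \zeta^2, \zeta^2)$ and $\rho_t = \rho$.

Forgetting the point labeled $0$ defines a fibration $M_{0,5} \to M_{0,4}$. The fiber is a four-punctured sphere, and its fundamental group $\Pi_0$ is normal in $\Pi$, with peripheral classes $T_{01}, T_{0x}, T_{0y}, T_{0 \infty}$. The restriction of $\rho$ to $\Pi_0$ has a linear lift $V$. To obtain it, fix the other four points, let $w$ be the position of the moving point, and take the fiberwise cohomology of the rank one local system with the monodromy of
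\[
(u - w)^{\mu_0} (u - 1)^{\mu_1} (u - x)^{\mu_x} (u - y)^{\mu_y}.
\]
Lemma~\ref{lem:Twist} applies, since $t_0 t_j \neq 1$ for all $j$. As $w$ approaches $j \in \{1,x,y\}$ we have $(m', m'') = (t_0 t_j, 1)$, and as $w \to \infty$ we have $(m', m'') = (t_\infty, t_0^{-1})$. The local monodromies of $V$ are thus diagonalizable, with eigenvalues
\[
(1, 1, t_0 t_j) \quad \text{for } j \in \{1, x, y\}, \qquad (t_0^{-1}, t_0^{-1}, t_\infty) \quad \text{at } \infty.
\]
These agree with the local monodromies of $W = W(\chi_\lam)|_{\Pi_0}$ in Lemma~\ref{lem:Eigen}(2).

The lattice $\Gam$ is Zariski dense in the simple group $\PGL_3(\bbC)$, hence so is its nontrivial normal subgroup $\rho(\Pi_0)$. In particular, $V$ is irreducible. Now apply the usual rigidity argument \cite[\S 1.1]{Katz}. Each local monodromy has a five-dimensional centralizer, so
\[
\chi\big(\bbP^1, \jmath_* \Hom(V, W)\big) = -2 \cdot 9 + 4 \cdot 5 = 2.
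\]
Hence $H^0$ or $H^2$ is nonzero, which gives a nonzero $\Pi_0$-map $V \to W$ or $W \to V$. It is an isomorphism, because $V$ is irreducible and both have rank three.

After conjugation, the projectivization $\rho'$ of $W(\chi_\lam)$ therefore agrees with $\rho$ on $\Pi_0$. For $\gam \in \Pi$, the element $\rho(\gam)^{-1} \rho'(\gam)$ centralizes the Zariski dense group $\rho(\Pi_0)$, so it is trivial.
\end{pf}

\begin{prop}\label{prop:Anosov}
For all sufficiently small $|s|$, the representation $\phi_s$ is $2$-dominated and faithful.
\end{prop}

\begin{pf}
The group $\Pi$ is generated by meridians, which act with finite order. So all determinants on $W(\chi_\lam)$ have modulus one, and a hermitian form that is preserved up to positive scalars is preserved exactly. By Proposition~\ref{prop:Identify} and Theorem~\ref{thm:DM}, $W(\chi_{\zeta^3})$ is a lift of $\rho$ to $\mathrm{U}(2,1)$, and $W(\chi_{\zeta^5})$ is its complex conjugate. For $\lam = \zeta^7$ the weights are $\frac{1}{8}(1,1,2,2,2)$, with sum $1$. Hence $W(\chi_{\zeta^7})$ and its complex conjugate $W(\chi_\zeta)$ are unitary.

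It follows that, for a suitable inner product, the singular values of $\gam \in \Pi$ on $W_0$ are
\[
e^{\ell},\ e^{\ell},\ 1, \dots, 1,\ e^{-\ell},\ e^{-\ell}.
\]
Here $\ell$ is the distance by which $\rho(\gam)$ moves the origin of $\bbB$, in a suitably scaled invariant metric. Thus $\sig_2 / \sig_3 = e^\ell$. Since $\Gam$ is cocompact, its orbit map is a quasi-isometry, and so $\phi_0$ is $2$-dominated. By Theorem~\ref{thm:Open}, so is $\phi_s$ for small $|s|$. The kernel of a $2$-dominated representation is finite. It is trivial here, because a Zariski dense subgroup of $\PGL_3(\bbC)$ has no nontrivial finite normal subgroup.
\end{pf}

%%%%%%%%%%%%%%%%%%%%
\section{Determination of the Zariski closure}\label{sec:Closure}
%%%%%%%%%%%%%%%%%%%%

We will twice use the following observation. The quotient of $\Pi$ by the normal closure of $T_{0x}, T_{0y}, T_{1x}, T_{1y}$ is
\begin{equation}\label{eq:Quotient}
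\pi_1\big(\bbC^2 \ssm \{x = y\}\big) \cong \bbZ,
\end{equation}
and each of $T_{xy}$ and $T_{x \infty}$ maps to a generator.

\subsection{Irreducibility}

We restrict $W_s$ to neighborhoods of two boundary divisors.

\begin{lem}\label{lem:Restrict}
There are two homomorphisms $\pi_1(P) \to \Pi$, independent of $s$, under which $W_s$ pulls back to
\[
\MC_i(U_s) \oplus \MC_{-i}(U_s) \qquad \text{and} \qquad \bbC^4 \oplus \MC_{-1}(U_s),
\]
respectively. The summands have ranks $6, 6$ and $4, 8$. Moreover, $T_{x \infty}$ has eigenvalue $1$ with multiplicity $4$ and eigenvalue $-1$ with multiplicity $8$.
\end{lem}

\begin{pf}
Let $\Omega \subset P$ be a compact pair of pants onto which $P$ deformation retracts.

First map $\Omega$ to $Y$ by $y \mapsto (y + \tau, y)$ for a fixed small $\tau \neq 0$. By the first row of Proposition~\ref{prop:Table}, the pullback of $W_s$ is the parabolic cohomology of the regions $|u - y| \ge \eta$, where $|\tau| \ll \eta \ll 1$. On the union of these regions, $q = 1 - (u - y)/\tau$ takes values in a punctured disk around $\infty$. Hence $q^* F \cong \calK_i(u - y) \oplus \calK_{-i}(u - y)$ there, which gives the first decomposition.

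Next map $\Omega$ to $Y$ by $y \mapsto (x,y)$ for a fixed large $x$. By the second row, the pullback is the parabolic cohomology of the regions $|u| \le R$, where $1 \ll R \ll |x|$. There $q - 1 = (u - y)/(y - x)$ is small, and $y - x$ stays in a disk that does not contain $0$. Hence $q^* F \cong \bbC \oplus \calK_{-1}(u - y)$, and the pullback is the sum of the constant local system $\Hp(P, U_s)$ and $\MC_{-1}(U_s)$. The automorphism $m'' = 1 \otimes b_y$ acts on these by $1$ and $-1$.

By \eqref{eq:Dim} and Lemma~\ref{lem:U}(1), the ranks of $\MC_{\pm i}(U_s)$, $\Hp(P, U_s)$, and $\MC_{-1}(U_s)$ are $14 - 8$, $12 - 8$, and $16 - 8$.
\end{pf}

\begin{prop}\label{prop:Irreducible}
Suppose that $2s, 2s' \notin \bbZ$. Then $W_s$ is irreducible. If $W_s \cong W_{s'} \otimes \psi$ for a character $\psi$ of $\Pi$, then $s' \equiv \pm s$ modulo $\bbZ$.
\end{prop}

\begin{pf}
The three middle convolutions in Lemma~\ref{lem:Restrict} are irreducible, by Lemma~\ref{lem:U}(3) and Theorem~\ref{thm:Katz}. The first decomposition shows that an invariant subspace of $W_s$ has dimension $0$, $6$, or $12$. The second shows that its dimension is at most $4$ or at least $8$. Thus $W_s$ is irreducible.

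Each of $T_{0x}, T_{0y}, T_{1x}, T_{1y}, T_{x \infty}$ has exactly one eigenvalue of multiplicity $8$, and it is the same on $W_s$ and $W_{s'}$. So $\psi$ is trivial on these five elements, and hence on $\Pi$ by \eqref{eq:Quotient}. Lemma~\ref{lem:Restrict} now gives $\MC_{-1}(U_s) \cong \MC_{-1}(U_{s'})$. Then $U_s \cong U_{s'}$ by Theorem~\ref{thm:Katz}, and Lemma~\ref{lem:U}(3) finishes the proof.
\end{pf}

\subsection{Density in $\SO_{12}$}

\begin{lem}\label{lem:Primitive}
For sufficiently small $s \neq 0$, there is no decomposition of $W_s$ as a direct sum of two or more nonzero subspaces permuted by $\Pi$.
\end{lem}

\begin{pf}
Suppose there is one. By irreducibility, $\Pi$ is transitive on the summands, so they have a common dimension $e$.

Assume first that $e \ge 3$, and let $T$ be one of $T_{0x}, T_{0y}, T_{1x}, T_{1y}$. Since $T^8 = 1$ on $W_s$, any nontrivial cycle of summands under $T$ has even length. The spectrum of $T$ on the sum of such a cycle is invariant under multiplication by $-1$. As $-1$ is not an eigenvalue of $T$, the eigenvalue $1$ does not occur on this sum. Lemma~\ref{lem:Eigen}(1) then gives $2 e \le 4$, which is false. So $T$ fixes every summand, and the permutation action factors through \eqref{eq:Quotient}. Therefore $T_{x \infty}$ permutes the summands in a single cycle and has trace zero. However, its trace is $-4$ by Lemma~\ref{lem:Restrict}.

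Now assume that $e \le 2$. Let $\Pi_1$ be the intersection of all subgroups of $\Pi$ of index at most $12$. It has finite index in $\Pi$, and it preserves each summand. The set of $s$ for which $\Pi_1$ preserves a subspace of $W_s$ of dimension $1$ or $2$ is closed, by compactness of Grassmannians. This set does not contain $0$, since $W_0|_{\Pi_1}$ is a sum of irreducible representations of dimension $3$ by Proposition~\ref{prop:Identify}. So this case cannot occur for small $s$.
\end{pf}

\begin{lem}\label{lem:Tensor}
There is no isomorphism $W_s \cong V_1 \otimes V_2$ of vector spaces, with both dimensions greater than one, under which $T_{0x}$ takes the form $h_1 \otimes h_2$.
\end{lem}

\begin{pf}
Both $h_j$ would be diagonalizable. Neither could be scalar, because $T_{0x}$ has a simple eigenvalue. If the dimensions are $2$ and $6$, then every eigenvalue of $h_1 \otimes h_2$ has multiplicity at most $6$. If they are $3$ and $4$, the bound is $2 \cdot 3 + 1 \cdot 1 = 7$. Both contradict Lemma~\ref{lem:Eigen}(1).
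\end{pf}

\begin{prop}\label{prop:Dense}
For sufficiently small $s \neq 0$, the image of $\Pi$ is Zariski dense in $\SO(W_s) \cong \SO_{12}(\bbC)$.
\end{prop}

\begin{pf}
Let $G$ be the identity component of the Zariski closure. It is reductive, since $W_s$ is irreducible. Its isotypic components are permuted by $\Pi$, so there is only one by Lemma~\ref{lem:Primitive}. Write $W_s = V_1 \otimes V_2$, where $G$ acts irreducibly on $V_1$ and trivially on $V_2$. The element $T_{0x}$ normalizes the algebra $\End(V_1) \otimes 1$ spanned by $G$, so it has the form $h_1 \otimes h_2$. By Lemma~\ref{lem:Tensor}, one of the $V_j$ is a line. If $V_1$ were a line, then $G$ would be trivial and the monodromy would be finite, contrary to Proposition~\ref{prop:Anosov}. Thus $G$ is irreducible. Its center consists of orthogonal scalars, so $G$ is semisimple.

Now $W_s$ is a tensor product of irreducible representations of the simple factors of $\mathrm{Lie}(G)$. If there is more than one factor, the dimensions are $(2,6)$, $(3,4)$, or $(2,2,3)$. In each case the largest dimension occurs only once, so $T_{0x}$ normalizes the corresponding factor. This again contradicts Lemma~\ref{lem:Tensor}. Hence $G$ is almost simple.

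The simple Lie algebras with an irreducible representation of dimension $12$ are $\mathfrak{sl}_2$, $\mathfrak{sl}_{12}$, $\mathfrak{sp}_{12}$, and $\mathfrak{so}_{12}$. Only for the last is the representation orthogonal.
\end{pf}

\subsection{Proof of Theorem~A}

Choose $N_0 \ge 3$ so that Propositions~\ref{prop:Anosov} and~\ref{prop:Dense} hold for $0 < s \le 1/N_0$, and let $N \ge N_0$. Throughout, $k$ runs over $(\bbZ / N)^* / \{\pm 1\}$. By Lemma~\ref{lem:Prym}, $\Lam_N$ is the image of $\Pi$ in $\prod_k \SO(W_{k/N})$.

\medskip

\noindent
\textbf{Part 1.} The $W_{k/N}$ are Galois conjugates of $W_{1/N}$, so $\bfM_\bbC$ maps onto every factor. Suppose that it is not the whole product. By Goursat's lemma for simple Lie algebras, the image of its Lie algebra in some pair of factors $k \neq k'$ is the graph of an isomorphism $\mathfrak{so}(W_{k/N}) \to \mathfrak{so}(W_{k'/N})$. This isomorphism is $\Pi$-equivariant. Every automorphism of $\mathfrak{so}_{12}$ is conjugation by an element of $\mathrm{O}_{12}(\bbC)$, so it is induced by a linear isomorphism $W_{k/N} \to W_{k'/N}$. The latter is $\Pi$-equivariant up to a character, by Schur's lemma. This contradicts Proposition~\ref{prop:Irreducible}. Therefore
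\[
\bfM_\bbC = \prod_k \SO(W_{k/N}).
\]

The Galois group of $\conj{\bbQ}/\bbQ$ permutes the factors in the same way as the characters of the $U_{k/N} \otimes F$. This action is transitive, and the stabilizer of a factor has fixed field $K_N$. So $\bfM$ is the restriction of scalars of a $K_N$-form of $\SO_{12}$. Since $K_N$ is totally real, each factor is defined over $\bbR$. A real form is determined by any Zariski dense subgroup that it contains, so Lemma~\ref{lem:Family} shows that each real factor is $\SO^*(12)$. This group has real rank three.

\medskip

\noindent
\textbf{Part 2.} Apply Corollary~\ref{cor:Factor} to $U = \bigoplus_k U_{k/N}$. It shows that the image of $\ker \rho$ in $\Lam_N$ is $\{\pm 1\}$, so there is a surjection $\Gam \to \Lam_N / \{\pm 1\}$. Its composition with the projection to $\PGL(W_{1/N})$ is $\phi_{1/N}$, which is faithful. Hence it is an isomorphism.

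\medskip

\noindent
\textbf{Part 3.} The group $\bfM(\bbZ)$ is a lattice in a power of $\SO^*(12)$, so it has Kazhdan's property (T). If $\Lam_N$ had finite index, then its quotient $\Gam$ would have property (T) as well. No lattice in $\PU(2,1)$ does. \qed

\begin{rem}
By the Lefschetz theorem, the fundamental group of a general line in $Y$ surjects onto $\Pi$. Thus $\Lam_N$ is also the monodromy group of a one-parameter family over a punctured line. Unlike the Wiman--Edge monodromy \cite{Stover}, it is not defined by congruence conditions modulo any integer.
\end{rem}

%%%%%%%%%%%%%%%%%%%%
\section{The period map}\label{sec:Period}
%%%%%%%%%%%%%%%%%%%%

Fix $N \ge N_0$. The lattice $H_\bbZ = H_N \cap H^1(C_{x,y}, \bbZ)$ defines a polarized integral variation of Hodge structure of weight one on $Y$, or equivalently a family of polarized abelian varieties. By Lemma~\ref{lem:Prym}, their dimension is $g = 48 [K_N : \bbQ]$. Let $\mathfrak{h}_g$ denote Siegel space.

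\begin{proof}[Proof of Theorem~B]
Let $\Lam' < \Lam_N$ be the subgroup acting trivially on $H_\bbZ / 3 H_\bbZ$. It is torsion-free, so by Theorem~A it maps isomorphically onto a torsion-free subgroup $\Gam' < \Gam$ of finite index. Then $S = \bbB / \Gam'$ is a smooth projective surface. By Theorem~\ref{thm:DM}, the finite cover $S^\circ$ of $Y$ defined by $\rho^{-1}(\Gam')$ is the complement of a divisor in $S$.

The monodromy group over $S^\circ$ is $\Lam' \times \{\pm 1\}$. Twist the variation by the quadratic character given by the second factor. This does not change the isomorphism class of any fiber, and the monodromy representation becomes
\[
\pi_1(S^\circ) \to \pi_1(S) = \Gam' \cong \Lam'.
\]
The lifted period map is therefore an equivariant holomorphic map to $\mathfrak{h}_g$, defined on the complement of a divisor in $\bbB$. Realize $\mathfrak{h}_g$ as a bounded convex domain. By the Riemann extension theorem and the maximum principle, the map extends to an equivariant holomorphic map $\Phi : \bbB \to \mathfrak{h}_g$. This descends to a morphism from $S$ to the fine moduli space of abelian varieties with level $3$ structure and the given type of polarization. Pulling back the universal family gives the required abelian scheme and proves (1).

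Suppose that the period map of $S$ contracts an irreducible curve. The family is constant over its normalization, so the monodromy there is trivial. By (1), the normalization lifts to $\bbB$. This is impossible, since $\bbB$ contains no compact curves. The period map of $S$ is thus proper with finite fibers, hence finite. In particular, the period map of $H_N$ has two-dimensional image.

Finally, $\phi_{1/N}$ is $2$-dominated, so the norm of $\gam \in \Gam'$ on $H_N \otimes \bbR$ grows at least exponentially in $|\gam|$. The orbit map $\Gam' \to \mathfrak{h}_g$ is therefore a quasi-isometric embedding. As $\Gam'$ acts cocompactly on $\bbB$ and $\Phi$ is equivariant, $\Phi$ is a quasi-isometric embedding too.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\end{document}
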